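# Which Outcome Models Can Be Balanced by Design?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Covariate balancing can make the unadjusted difference in means semiparametrically efficient, but only for some outcome models. We determine which. Our main result is an inequality valid for every design and every covariate distribution. On a Kullback–Leibler scale, the variance reductions achieved along orthogonal functions of the covariates sum to at most a constant times the sample size $n$. It follows that some design is uniformly efficient over a uniformly square integrable class of outcome models if and only if the class can be approximated by a linear space of dimension $o(n)$. An explicit design is efficient whenever any design is. If arbitrary estimators and response-adaptive assignment are allowed, the criterion for a bounded class becomes metric entropy $o(n)$. Applications give exact thresholds for additive, interaction, sparse and smooth models.

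*Keywords*: Covariate Balance, Semiparametric Efficiency, Kolmogorov Width, Discrepancy.

*JEL Codes*: C14, C21, C90.

## 1 Introduction

Experimenters balance covariates so that a simple estimator will be precise. With a fixed covariate distribution, fine stratification makes the difference in means attain the Hahn (1998) efficiency bound (Bai, Romano and Shaikh, 2022; Bai et al., 2023). With many covariates, close matches no longer exist.

Cytrynbaum (2024) responds by matching on a few covariates and rerandomizing on the others, and shows that this design behaves like partially linear adjustment. Cytrynbaum (2026) gives designs that balance additive and bivariate models. He also proves that no design is uniformly efficient over certain smoothness classes unless the dimension is $o(\log n)$.

These results concern particular classes, and they leave the general question open. Given a class of outcome models, is there any design that balances it? A design may be an arbitrarily complicated function of the whole covariate sample. One might therefore hope for designs that exploit sparsity or an unknown index, as regression methods do.

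We show that no such designs exist. The paper has three main results.

1. In Section 3, we prove that every design obeys a *balance budget* of order $n$. The inequality holds in finite samples, with no assumption on the covariate distribution. It implies that each design leaves at least the residual variance of a linear adjustment, up to an explicit factor.

2. In Section 4, we show that uniform efficiency by design is possible exactly when the Kolmogorov width of the class vanishes at some dimension $o(n)$. The width also gives minimax rates. When it is stable around dimension $n$, it gives the exact limit of the minimax excess variance.

3. In Section 5, we allow every estimator and every response-adaptive design. Uniform efficiency is then possible exactly when the class has metric entropy $o(n)$, and in that case independent coin flips suffice.

Section 6 applies these criteria. For example, models with interactions of order $q$ among $d$ covariates can be balanced if and only if $d^q=o(n)$.

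### 1.1 Related Literature

The closest work is Cytrynbaum (2026), who introduced the minimax analysis of excess variance, building on Kallus (2018). He proves design-agnostic lower bounds for Hölder and Sobolev classes when the covariates have a density bounded above and below. He attains the Sobolev rates for smoothness at most $d/2$, up to logarithms, with a kernel version of the Gram–Schmidt walk of Harshaw et al. (2024). His designs accommodate $d=o(n)$ for additive models and $d=o(\sqrt n)$ for bivariate models, again up to logarithms. We give a necessary and sufficient condition for general classes and covariate distributions. For rerandomization (Morgan and Rubin, 2012) with a growing number of covariates, see Wang and Li (2022).

Our lower bound borrows the digit expansion and volume comparison behind the determinant bound of Lovász, Spencer and Vesztergombi (1986). See Larsen (2019) for a Euclidean version. Those results concern the worst subset of a given collection of vectors. We need a bound for an iid sample, where sharp results typically assume a regular distribution (Turner, Meka and Rigollet, 2020). The new step is a determinant bound for subsets chosen independently of the data.

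The design in Section 4 is a variant of the sub-isotropic rounding of Bansal and Garg (2017) and Bansal (2019). It is also related to the cube method of Deville and Tillé (2004).

Section 5 uses the class of experiments in Armstrong (2022), who shows that they cannot improve on the optimized Hahn bound. We ask when that bound is uniformly attainable, a concern that goes back to Robins and Ritov (1997). The sufficiency argument there is standard sample splitting, as in Wager et al. (2016).

## 2 Framework and Designs

Let $(X_i,Y_i(1),Y_i(0))_{i=1}^n$ be iid, with square integrable outcomes. The covariate $X$ has an arbitrary distribution $P$ on a standard Borel space. We write $\|\cdot\|$ and $\operatorname{dist}$ for the norm and distance in $L_2(P)$, and $|\cdot|$ for the Euclidean norm. Fix a treatment proportion $p=l/k\in(0,1)$ in lowest terms, let $k$ divide $n$, and put $v=p(1-p)$.

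**Definition 2.1** (Design). A design is a measurable rule $D=D(X_{1:n},\omega)\in\{0,1\}^n$, where the seed $\omega$ is independent of the data and $\Pr(D_i=1\mid X_{1:n})=p$ for all $i$.

This covers matched tuples and the Gram–Schmidt walk. For $p=1/2$, it covers finely stratified rerandomization with a symmetric acceptance region. The rule may depend on $P$ and need not be computable.

*Excess Variance.* Let $\mu_1,\mu_0$ and $\sigma_1^2,\sigma_0^2$ be the conditional means and variances of the potential outcomes given $X$. The estimand is $\theta=E[Y(1)-Y(0)]$, and the efficiency bound is

$$V^*=\operatorname{Var}(\mu_1-\mu_0)+E[\sigma_1^2/p+\sigma_0^2/(1-p)].$$

With $Y_i=Y_i(D_i)$ and $H_i=(D_i-p)/v$, the unadjusted estimator is $\hat\theta=n^{-1}\sum_iH_iY_i$. It is the difference in means when exactly $np$ units are treated.

Call $f=(1-p)\mu_1+p\mu_0$ the *outcome model*. Then

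$$H_iY_i=(\mu_1-\mu_0)(X_i)+H_if(X_i)+H_i\big(Y_i-\mu_{D_i}(X_i)\big).$$

The sums over $i$ of the three terms are uncorrelated. As in Kallus (2018) and Cytrynbaum (2026), this gives

$$n\operatorname{Var}(\hat\theta)=V^*+\frac{\mathcal E(f)}{v},\qquad \mathcal E(f)=\frac1{nv}E\Big[\Big(\sum_{i=1}^n(D_i-p)f(X_i)\Big)^2\Big].\tag{1}$$

The map $\mathcal E$ is a bounded nonnegative quadratic form on $L_2(P)$. Independent coin flips give $\mathcal E(f)=\|f\|^2$.

**Definition 2.2** (Minimax Imbalance and Width). For a class $\mathcal F\subseteq L_2(P)$, let

$$R_n(\mathcal F)=\inf_{\text{designs}}\ \sup_{f\in\mathcal F}\mathcal E(f),\qquad \delta_m(\mathcal F)=\inf_{\dim L\le m}\ \sup_{f\in\mathcal F}\operatorname{dist}(f,L),$$

where $L$ ranges over linear subspaces of $L_2(P)$.

Thus $R_n/v$ is the minimax excess variance, and $\delta_m$ is the Kolmogorov width. In asymptotic statements $p$ is fixed, while $P$ and $\mathcal F$ may change with $n$.

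## 3 The Balance Budget

Restrict $\mathcal E$ to an $m$-dimensional subspace of $L_2(P)$ and let $a_1\le\dots\le a_m$ be its eigenvalues. Each $a_j$ is the variance of an imbalance, relative to its variance under coin flips. Define the cost

$$\rho(a)=a-1-\log a\quad(0\le a<1),\qquad \rho(a)=0\quad(a\ge1).$$

**Theorem 3.1** (Balance Budget). *There is a constant $C_k$, depending only on $k$, such that for every $n$, every $P$, every design and every finite-dimensional subspace,*

$$\sum_{j=2}^m\rho(a_j)\le C_kn.\tag{2}$$

The first eigenvalue must be omitted, since fixing the group sizes balances constants exactly.

For $a<1$, $\rho(a)/2$ is the Kullback–Leibler divergence of $N(0,a)$ from $N(0,1)$. So (2) is what one would predict if imbalances were Gaussian and the design selected an event of probability at least $2^{-n}$.

Such a counting argument fails for general covariates. Suppose $p=1/2$ and $X$ has $\epsilon n$ equally likely categories, with $\epsilon$ small. The expected number of allocations that balance every category is exponentially large. Yet a typical sample has no such allocation, because many categories have odd size. Our proof turns this parity obstruction into an argument that works for all $P$.

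**Corollary 3.2** (Linear Domination). *For every design and every $m\ge1$, there is a subspace $L$ with $\dim L\le m$ such that, for all $f\in L_2(P)$,*

$$\mathcal E(f)\ge t(m/n)\operatorname{dist}(f,L)^2,\qquad t(x)=\max\Big\{e^{-1-C_k/x},\ 1-\sqrt{2C_k/x}\Big\}.\tag{3}$$

*In particular, $R_n(\mathcal F)\ge t(m/n)\,\delta_m(\mathcal F)^2$ for every class $\mathcal F$.*

The space $L$ depends on the design and on $P$, but not on $f$. The factor $t(x)$ is positive for all $x>0$ and tends to one as $x\to\infty$. This is a converse to results showing that particular designs perform linear adjustment.

**Remark 3.3** (Sharpness). Both ends of $\rho$ have the correct order. Take $p=1/2$.

First let $X=(J,U)$ be uniform on $\{1,\dots,m\}\times[0,1]$, with $m\le n$. Within each cell, split the units to equalize the sums of $U$ as closely as possible, and treat a random side. For $s$ uniform numbers the optimal difference is at most one and has mean at most $Ce^{-cs}$ (Lueker, 1998). On the span of the functions $U1(J=j)$, all eigenvalues are therefore at most $C'e^{-c'n/m}$.

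Next let $X\sim N(0,I_m)$ with $m\ge4n$. Choose each sign greedily to shorten $Z_i=\sum_{j\le i}(2D_j-1)X_j$, starting with a coin flip. Then $E|Z_{i+1}|^2=E|Z_i|^2+m-2\sqrt{2/\pi}\,E|Z_i|$. The least singular value bound for Gaussian matrices gives $E|Z_i|\ge\sqrt i(\sqrt m-\sqrt i)$. By rotation invariance, all eigenvalues on linear functions are at most $1-c\sqrt{n/m}$.

**Remark 3.4** (Other Assignment Rules). Without the condition $\Pr(D_i=1\mid X_{1:n})=p$, Theorem 3.1 holds with $a_j$ replaced by $a_jv/\min(p,1-p)^2$ and a larger constant. Deterministic designs and all forms of rerandomization are therefore covered as well.

## 4 Efficiency by Design

We next construct a design that matches Corollary 3.2. It moves a vector of fractional assignments to a vertex of the unit cube.

**Definition 4.1** (Balancing Walk). For $2\le j\le n$, fix a linear space of functions $L^{(j)}$ that contains the constants and has dimension less than $j$. Start from $z=(p,\dots,p)$. While the active set $A=\{i:0<z_i<1\}$ is nonempty, repeat the following.

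1. (Constraints). Let $\mathcal W$ be the space of vectors $u$ supported on $A$ with $\sum_iu_ig(X_i)=0$ for all $g\in L^{(|A|)}$. Put $\beta=|A|/(|A|-\dim L^{(|A|)})$.

2. (Directions). Find $U\succeq0$ with trace one, range in $\mathcal W$, and $U\preceq\beta\operatorname{diag}(U)$. Write $U=\sum_ju_ju_j'$ with nonzero $u_j\in\mathcal W$.

3. (Step). Let $t_j^\pm>0$ be the largest numbers with $z\pm t_j^\pm u_j\in[0,1]^n$. Choose $j$ with probability proportional to $1/(t_j^+t_j^-)$. Move to $z+t_j^+u_j$ with probability $t_j^-/(t_j^++t_j^-)$, and otherwise to $z-t_j^-u_j$.

Return $D=z$.

Lemma B.1 shows that step 2 is feasible. The sum $\sum_iz_i=np$ is preserved and is an integer, so $|A|$ never equals one. Each step removes a unit from $A$. The walk thus solves at most $n$ semidefinite programs and treats exactly $np$ units.

**Proposition 4.2** (Linear Balance). *Let $L$ contain the constants, with $\dim L\le m$, and let $\epsilon\in(0,1)$. Take $L^{(j)}=L$ for $j\ge m/\epsilon$, and let $L^{(j)}$ be the constants otherwise. The walk is a design, and for all $f\in L_2(P)$ and $B>0$,*

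$$\mathcal E(f)\le\frac{\operatorname{dist}(f,L)^2}{1-\epsilon}+\frac1{2v}\Big(\frac{B^2m}{\epsilon n}+E[f^21(|f|>B)]\Big).$$

No condition on leverage is needed. Combining the two bounds answers the question in the title.

**Theorem 4.3** (Efficiency by Design). *Let $\mathcal F_n\subseteq L_2(P_n)$ satisfy $\lim_{B\to\infty}\sup_n\sup_{f\in\mathcal F_n}E[f^21(|f|>B)]=0$. The following are equivalent.*

*(a) Some sequence of designs has $n\operatorname{Var}(\hat\theta)-V^*\to0$ uniformly over $f\in\mathcal F_n$.*

*(b) $\delta_{m_n}(\mathcal F_n)\to0$ for some sequence $m_n=o(n)$.*

*(c) Statement (a) holds for a sequence of balancing walks.*

*The implication from (a) to (b) needs no integrability assumption.*

Neither convexity nor symmetry of the class is required. The width also measures how much is lost when efficiency is out of reach.

**Theorem 4.4** (Minimax Value). *Suppose $|f|\le B$ for all $f\in\mathcal F$.*

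*(a) For all $m\ge0$ and $m'\ge1$,*

$$t(m'/n)\,\delta_{m'}(\mathcal F)^2\le R_n(\mathcal F)\le\delta_m(\mathcal F)^2+\frac{B^2}{v}\sqrt{\frac{m+1}{n}}.$$

*Hence, for fixed $B$, if $\delta_{m_n}(\mathcal F_n)$ and $\delta_{m_n'}(\mathcal F_n)$ have the same limit $\delta$ for some $m_n\ll n\ll m_n'$, then $R_n(\mathcal F_n)\to\delta^2$.*

*(b) Let $0<\alpha<1/2$. Suppose $\delta_m(\mathcal F)\ge cm^{-\alpha}$ for $m\ge1$, and the width in the supremum norm is at most $C(m+1)^{-\alpha}$ for $m\ge0$. Then $R_n(\mathcal F)\asymp n^{-2\alpha}$.*

For example, take a Hölder ball of order $s<d/2$ on $[0,1]^d$ and a covariate density bounded below. The classical width bounds hold with $\alpha=s/d$, so the minimax rate is $n^{-2s/d}$, without logarithmic factors.

## 5 Adjustment and Adaptive Assignment

We now let the experimenter use outcomes. In an *adaptive experiment*, $D_i$ is any function of $X_{1:n}$, a seed, and $Y_1,\dots,Y_{i-1}$. Treatment probabilities are unrestricted, and the estimator is any function of the data and the seed.

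Let $\mathcal M_n(K)$ be the set of populations with $X\sim P_n$, outcome model in $\mathcal F_n$, and conditional second moments of both potential outcomes at most $K$. Let $\mathcal N_n(\epsilon)$ be the size of a smallest $\epsilon$-net of $\mathcal F_n$ in $L_2(P_n)$, with centers in $\mathcal F_n$.

**Theorem 5.1** (Efficiency by Any Method). *Suppose all functions in $\bigcup_n\mathcal F_n$ are bounded by $B$. The following are equivalent.*

*(a) For every $K\ge B^2$, there are adaptive experiments and estimators $\tilde\theta_n$ with*

$$\limsup_n\sup_{\mathcal M_n(K)}\big\{nE(\tilde\theta_n-\theta)^2-V^*\big\}\le0.$$

*(b) $\log\mathcal N_n(\epsilon)=o(n)$ for every $\epsilon>0$.*

*Under (b), the bound is attained by independent coin flips followed by adjustment. It is also attained by a pilot of size $o(n)$, followed by a balancing walk and the second-wave difference in means.*

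So balancing never enlarges the collection of bounded classes on which uniform efficiency is attainable at all noise levels. Its first-order role is to make adjustment unnecessary, and Theorem 4.3 says exactly when it can do so.

## 6 Applications

Let $X$ be uniform on $[0,2\pi]^d$, with $d=d_n$. Let $\mathcal S_r$ contain the periodic functions with $|f|\le2$ and $E|\nabla f|^2\le r$. We use three elementary facts.

- For an integer $R\ge0$, keeping the Fourier frequencies $b\in\mathbb Z^d$ with $|b|^2\le R$ approximates $\mathcal S_r$ with squared error at most $r/(R+1)$. There are at most $(2d+1)^R$ such frequencies.
- A class containing $J$ orthogonal functions of norm $c$ has $\delta_m^2\ge c^2(1-m/J)$.
- The functions $g_S=\sqrt{2/q}\cos(\sum_{j\in S}x_j)$ with $|S|=q$ are orthogonal, lie in $\mathcal S_1$, and have squared norm $1/q$.

**Example 6.1** (Interactions). Fix $q$, and consider the members of $\mathcal S_1$ that are sums of functions of at most $q$ covariates. At most $((2R+1)d)^q$ frequencies with $|b|^2\le R$ occur, and the class contains $\binom dq$ functions $g_S$ with $|S|=q$. By Theorem 4.3, an efficient design exists if and only if $d^q=o(n)$. For $q=1,2$, this gives exact versions, on the present classes, of the thresholds in Cytrynbaum (2026).

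**Example 6.2** (Smooth Models). If $d^q\ll n\ll d^{q+1}$ for an integer $q\ge0$, the three facts and Theorem 4.4 give

$$R_n(\mathcal S_1)\to\frac1{q+1}.$$

Similarly, an efficient design exists if and only if $\log d=o(\log n)$. Both conclusions are unchanged if we restrict $\mathcal S_1$ to single-index functions, because each $g_S$ is one.

The threshold depends on how smoothness is normalized. For $\mathcal S_d$, which bounds the average squared partial derivative, it is $d=o(\log n)$. Indeed, at most $(2e(R+1))^d$ frequencies have $|b|^2\le Rd$. Conversely, $\mathcal S_d$ contains the $R^d$ orthogonal functions $\sqrt2R^{-1}\cos(b'x)$ with $b\in\{1,\dots,R\}^d$.

**Example 6.3** (One Relevant Covariate). Let $\mathcal F_n=\{\sqrt2\cos x_j:j\le d\}$. An efficient design exists if and only if $d=o(n)$. If $d\gg n$, then $R_n\to1$, so no design improves on coin flips in the worst case. By Theorem 5.1, adjustment is efficient if and only if $\log d=o(n)$.

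## 7 Recommendations for Practice

To judge whether a model can be balanced, count the fixed features needed to approximate it. If this number is small relative to $n$, balance those features. If it is not, no other outcome-blind design will be uniformly efficient. Structure that must be learned, such as an unknown sparse support among very many covariates, calls for a pilot or for adjustment.

Three limitations remain. The constant $C_k$ is not optimized. The proof of the budget uses that $p$ is rational. Finally, when the width changes at dimensions of order $n$, we bound $R_n$ but do not identify its limit.

## Appendix A. Proof of the Balance Budget

**Proof Strategy.** We run the design on many $n$-element subsets of a pool of $2n$ units. The resulting assignment vectors can be combined into a random vector that is uniform modulo the integer lattice. This bounds a determinant from below and controls the small eigenvalues. A separate symmetrization argument controls the eigenvalues near one.

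Throughout, the pool is $\{0,1,\dots,M\}$ with $M=2n-1$, and $\kappa=1/(8\pi ek^2)$.

### A.1 Determinant Bounds

**Lemma A.1** (Lattice Bound). *There is a distribution $\nu$ on $n$-element subsets of the pool, depending only on $n$ and $k$, with the following property. For each such $S$, let $D^S$ be any random element of $\{0,1\}^S$. Put $w_i^S=D_i^S-p$ for $i\in S$ and $w_i^S=0$ otherwise. Then $\Sigma=\sum_S\nu(S)E[w^S(w^S)']$ satisfies $\operatorname{tr}\Sigma\le n$ and*

$$\det\Sigma_{TT}\ge\kappa^{|T|}\quad\text{for all }T\subseteq\{1,\dots,M\}.$$

*Proof.* The trace bound is immediate.

Fix $x\in(\mathbb Z/k\mathbb Z)^M$. Choose $c_0,\dots,c_M\in\{0,\dots,k-1\}$ with $c_i\equiv x_i$ for $i\ge1$ and $\sum_ic_i=kq$ for an integer $q$. At least $q$ entries are nonzero. Subtract $k$ from $q$ of them, so that now $\sum_ic_i=0$ and $|c_i|\le k-1$.

List each $i$ with $c_i>0$ exactly $c_i$ times in succession, and deal the list cyclically into $k-1$ piles. No pile contains a unit twice. Do the same for the negative entries. The two lists have equal length, so the $t$-th positive and negative piles are disjoint sets of a common size $s\le n$. Add to both piles the same $n-s$ of the remaining $2n-2s$ units. This gives $n$-element sets $S_t,S_t'$ with

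$$\sum_{t=1}^{k-1}(1_{S_t}-1_{S_t'})=c.$$

Now let $x$ be uniform, and let $\nu$ be the law of a set picked uniformly from these $2(k-1)$ sets. Given $x$, draw the corresponding assignment vectors and put

$$\xi=k\sum_{t=1}^{k-1}(w^{S_t}-w^{S_t'}).$$

The vector $kw^S$ has integer entries and is congruent to $-l1_S$ modulo $k$. Since $l$ and $k$ are coprime, coordinates $1,\dots,M$ of $\xi$ are jointly uniform modulo $k$. By Cauchy–Schwarz, $E[\xi\xi']\preceq4k^2(k-1)^2\Sigma$.

Take iid copies $\xi^{(j)}$ and let $Z=\sum_{j\ge1}k^{-j}\xi^{(j)}$. This is a bounded random vector with

$$\operatorname{Cov}(Z)=\frac{\operatorname{Cov}(\xi)}{k^2-1}\preceq4k^2\Sigma.$$

Let $b$ be a nonzero integer vector supported on $T$. Write $b=k^{j-1}\tilde b$ with $\tilde b\not\equiv0$ modulo $k$. The $j$-th factor of $E\exp(2\pi\mathrm i\,b'Z)$ is $E\exp(2\pi\mathrm i\,\tilde b'\xi/k)=0$. Hence $Z_T$ is uniform modulo $\mathbb Z^T$.

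It follows that the probability that $Z_T$ lies in a Borel set is at most the Lebesgue measure of that set. So $Z_T$ has a density bounded by one, and its differential entropy is nonnegative. The Gaussian maximizes entropy at a given covariance, so $\det(2\pi e\operatorname{Cov}(Z_T))\ge1$. ∎

**Lemma A.2** (Trace Inequalities). *Let $\Sigma_0\succeq0$ be an $M\times M$ matrix whose principal minors of order $r$ are all at least $\kappa^r$, for every $r$. For every $G\succ0$,*

$$\operatorname{tr}(\Sigma_0G)\ge\kappa M(\det G)^{1/M},\qquad \operatorname{tr}(\Sigma_0G)\ge\kappa\sum_{i=1}^M\frac1{(G^{-1})_{ii}}.$$

*Proof.* The first bound is the arithmetic–geometric mean inequality.

For the second, put $\ell_i=1/(G^{-1})_{ii}$, relabel so that $\ell_1\ge\dots\ge\ell_M$, and let $\Lambda=\operatorname{diag}(\ell_i)$. Let $s_1\ge\dots\ge s_M$ be the singular values of $\Sigma_0^{1/2}\Lambda$. By eigenvalue interlacing, $\prod_{j\le r}s_j^2$ is at least the leading $r\times r$ minor of $\Lambda\Sigma_0\Lambda$. Thus $\prod_{j\le r}s_j\ge\prod_{j\le r}\sqrt\kappa\,\ell_j$ for every $r$.

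For decreasing positive sequences, domination of all partial products implies domination of the sums (Bhatia, 1997, Chapter II). Combining this with Cauchy–Schwarz for the trace norm,

$$\sqrt\kappa\sum_i\ell_i\le\sum_is_i\le|\Sigma_0^{1/2}G^{1/2}|_F\,|G^{-1/2}\Lambda|_F=\Big(\operatorname{tr}(\Sigma_0G)\sum_i\ell_i\Big)^{1/2}.\qquad∎$$

### A.2 Eigenvalue Bounds

Let $\phi_1,\dots,\phi_m$ be orthonormal eigenfunctions for $a_1\le\dots\le a_m$.

**Lemma A.3** (Small Eigenvalues). *For $m\ge2$, we have $\sum_{j=2}^m\log(1/a_j)\le(m+2n)\log(4/\kappa)$.*

*Proof.* Draw $X_0,\dots,X_M$ iid from $P$ and run the design on each $n$-element subset. Let $\Sigma$ be the matrix of Lemma A.1, computed conditionally on the pool. Let $\Sigma_0$ be its block indexed by $1,\dots,M$. Each fixed subset is an iid sample of size $n$. So for every $f$, the vector $\mathbf f=(f(X_i))_{i=0}^M$ satisfies

$$E[\mathbf f'\Sigma\mathbf f]=nv\,\mathcal E(f).$$

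Fix $\eta>0$ and put $u(x)=(\phi_j(x)/\sqrt{a_j+\eta})_{j\le m}$. Let $\mathbf U$ have rows $u(X_i)'$. Then $E\operatorname{tr}(\Sigma\mathbf U\mathbf U')\le nm$. Choose $x_0$ for which this bound also holds conditionally on $X_0=x_0$, and condition on that value from now on.

Let $O$ be an $m\times(m-1)$ matrix with orthonormal columns orthogonal to $u(x_0)$. Put $y_i=O'u(X_i)$, so that $y_0=0$ and $y_1,\dots,y_M$ are iid. By interlacing, $\Gamma=E[y_1y_1']$ satisfies

$$\det\Gamma\ge\prod_{j=2}^m(a_j+\eta)^{-1}.\tag{4}$$

Let $\mathbf Y$ have rows $y_1',\dots,y_M'$ and put $G=I_M+\mathbf Y\mathbf Y'/m$. Since $y_0=0$, we have $\operatorname{tr}(\Sigma_0\mathbf Y\mathbf Y')\le\operatorname{tr}(\Sigma\mathbf U\mathbf U')$. Hence $E\operatorname{tr}(\Sigma_0G)\le2n\le2M$. Lemma A.2, Jensen's inequality and the exchangeability of the $y_i$ give

$$E\log\det G\le M\log(2/\kappa),\qquad E\big[1/(G^{-1})_{11}\big]\le2/\kappa.\tag{5}$$

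Let $\widehat\Gamma=I_{m-1}+m^{-1}\sum_{i=2}^My_iy_i'$. Its determinant is the minor of $G$ obtained by deleting the first row and column. The matrix determinant lemma gives

$$\frac1{(G^{-1})_{11}}=\frac{\det G}{\det\widehat\Gamma}=1+\frac{y_1'\widehat\Gamma^{-1}y_1}{m}.$$

In particular, $\det\widehat\Gamma\le\det G$. As $y_1$ is independent of $\widehat\Gamma$, (5) implies $E\operatorname{tr}(\Gamma\widehat\Gamma^{-1})\le2m/\kappa$. By the arithmetic–geometric mean and Jensen inequalities,

$$\log\det\Gamma\le E\log\det\widehat\Gamma+(m-1)\log\frac{2m}{\kappa(m-1)}\le(M+m)\log(4/\kappa).$$

Combine this with (4) and let $\eta\downarrow0$. ∎

**Lemma A.4** (Moderate Eigenvalues). *We have $Q:=\sum_{j=1}^m(1-a_j)_+^2\le289n/v^2$.*

*Proof.* Put $\lambda_j=(1-a_j)_+$, $u_i=(\sqrt{\lambda_j}\phi_j(X_i))_{j\le m}$ and $w_i=D_i-p$. Then $\Gamma=E[u_1u_1']=\operatorname{diag}(\lambda_j)$ has operator norm at most one, and $\operatorname{tr}\Gamma^2=Q$. We have $E|\sum_iw_iu_i|^2=nv\sum_j\lambda_ja_j$, and the diagonal terms contribute $nv\sum_j\lambda_j$. Therefore

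$$nvQ=-E\sum_{i\ne j}w_iw_ju_i'u_j=-4E\sum_{i\in I,\,j\notin I}w_iw_ju_i'u_j,\tag{6}$$

where $I$ is an independent, uniformly random subset of $\{1,\dots,n\}$.

Fix $I$, and let $\varepsilon_i$ be independent random signs. For any fixed bounded set $T\subset\mathbb R^m$, symmetrization and the contraction principle (Ledoux and Talagrand, 1991, Chapter 4) give

$$E\sup_{t\in T}\sum_{i\in I}|u_i't|\le n\sup_{t\in T}|\Gamma^{1/2}t|+2E\sup_{t\in T}\sum_{i\in I}\varepsilon_iu_i't.\tag{7}$$

Apply (7) conditionally on $(u_j)_{j\notin I}$, with $T=\{\sum_{j\notin I}c_ju_j:|c_j|\le1\}$. This set contains $\sum_{j\notin I}w_ju_j$. The last term of (7) has expectation

$$2\sum_{j\notin I}E\Big|u_j'\sum_{i\in I}\varepsilon_iu_i\Big|\le2n\sqrt{nQ}.$$

For the other term, apply (7) to the complement of $I$ and the set $\{\Gamma^{1/2}b:|b|\le1\}$:

$$E\sup_{t\in T}|\Gamma^{1/2}t|=E\sup_{|b|\le1}\sum_{j\notin I}|u_j'\Gamma^{1/2}b|\le n+2\sqrt{nQ}.$$

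Substituting in (6) gives $nvQ\le4n^2+16n\sqrt{nQ}$. Solving this quadratic inequality yields $\sqrt{Q/n}\le17/v$. ∎

### A.3 Proof of Main Results

*Proof of Theorem 3.1.* For $1/2<a<1$, we have $\rho(a)=\sum_{r\ge2}(1-a)^r/r\le(1-a)^2$. These eigenvalues contribute at most $Q$ to (2).

Let $m_0$ be the number of eigenvalues that are at most $1/2$. Then $m_0\le4Q$. If $m_0\ge2$, apply Lemma A.3 to the span of $\phi_1,\dots,\phi_{m_0}$ and use $\rho(a)\le\log(1/a)$. In all cases,

$$\sum_{j=2}^m\rho(a_j)\le Q+(4Q+2n)\log(4/\kappa).$$

Lemma A.4 and $v\ge1/k^2$ finish the proof.

For Remark 3.4, note that the treatment probabilities were used only to evaluate the diagonal terms before (6). Put $v_0=\min(p,1-p)^2$, so that $w_i^2\ge v_0$. With $\lambda_j=(1-a_jv/v_0)_+$, the first equality in (6) becomes an upper bound on $nv_0Q$. The rest of the argument is unchanged. ∎

*Proof of Corollary 3.2.* Let $t^*\in(0,1)$ solve $\rho(t^*)=C_kn/m$. The inequalities $\rho(a)\ge-1-\log a$ and $\rho(a)\ge(1-a)^2/2$ on $(0,1)$ give $t^*\ge t(m/n)$.

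Let $L$ be the spectral subspace for $[0,t^*)$ of the self-adjoint operator that represents $\mathcal E$. Suppose $L$ contained a subspace of dimension $m+1$. All eigenvalues on that subspace would be less than $t^*$, so the left side of (2) would exceed $m\rho(t^*)=C_kn$. Hence $\dim L\le m$. The spectral theorem gives $\mathcal E(f)\ge t^*\operatorname{dist}(f,L)^2$. ∎

## Appendix B. Additional Proofs

### B.1 The Balancing Walk

The first lemma is a form of a result of Bansal and Garg (2017). We include a short proof.

**Lemma B.1** (Directions). *Let $\mathcal W\subseteq\mathbb R^s$ be a nonzero subspace and $\beta\ge s/\dim\mathcal W$. There is $U\succeq0$ with trace one, range in $\mathcal W$, and $U\preceq\beta\operatorname{diag}(U)$.*

*Proof.* Let $G\succ0$ and $\Lambda=\operatorname{diag}(G)$. The matrix $\Lambda^{-1/2}G\Lambda^{-1/2}$ has trace $s$, so its compression to $\Lambda^{1/2}\mathcal W$ has an eigenvalue at most $\beta$. Thus some unit vector $u\in\mathcal W$ has $u'Gu\le\beta u'\Lambda u$. Equivalently, $U=uu'$ satisfies $\operatorname{tr}(G(\beta\operatorname{diag}(U)-U))\ge0$.

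By compactness, such a $u$ exists for every $G\succeq0$. Apply the minimax theorem to this bilinear function, over trace-one $G\succeq0$ and trace-one $U\succeq0$ with range in $\mathcal W$. ∎

To make the walk measurable, take the solution of least Frobenius norm and a fixed measurable factorization.

*Proof of Proposition 4.2.* Condition on $X_{1:n}$ and let $\Delta_t$ be the increment at step $t$. Given the past and the chosen index $j$, it has mean zero and second moment $t_j^+t_j^-u_ju_j'$. So the walk is a martingale, which shows that it is a design. Given only the past, the second moment of $\Delta_t$ is a multiple of $U$.

Let $A_t$ and $\beta_t$ be the active set and constant at step $t$. Let $g_t\in L^{(|A_t|)}$ be chosen as a function of $|A_t|$. The increment is orthogonal to $(g_t(X_i))_i$, and martingale increments are uncorrelated. Using $U\preceq\beta_t\operatorname{diag}(U)$, we obtain

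$$nv\,\mathcal E(f)\le E\sum_t\beta_t\sum_i\Delta_{ti}^2\,(f-g_t)(X_i)^2.\tag{8}$$

Moreover, $E[\sum_t\Delta_{ti}^2\mid X_{1:n}]=v$. From any stopping time onward, the conditional expectation of the remaining sum is $z_i(1-z_i)$. This is at most $1/4$ for active units and zero for the others.

While $|A_t|\ge m/\epsilon$, we have $\beta_t\le1/(1-\epsilon)$. Take $g_t$ to be the projection of $f$ on $L$. These steps contribute at most $nv\operatorname{dist}(f,L)^2/(1-\epsilon)$ to (8).

Afterward $\beta_t\le2$, and we take $g_t=0$. Let $A$ be the active set when this second phase begins, so that $|A|<m/\epsilon$. Its contribution is at most

$$\frac12E\sum_{i\in A}f(X_i)^2\le\frac12\Big(\frac{B^2m}{\epsilon}+nE[f^21(|f|>B)]\Big).\qquad∎$$

*Proof of Theorem 4.3.* Assume (a). Then $r_n=\max\{R_n(\mathcal F_n),1/n\}\to0$. For large $n$, put $m_n=\lceil2C_kn/\log(1/r_n)\rceil$, which is $o(n)$. Then $t(m_n/n)\ge\sqrt{r_n}/e$, and Corollary 3.2 gives $\delta_{m_n}(\mathcal F_n)^2\le e\sqrt{r_n}$. This proves (b).

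Assume (b). Add the constants to a nearly optimal space of dimension at most $m_n$, and apply Proposition 4.2 with $\epsilon=\sqrt{(m_n+1)/n}$. Letting $n\to\infty$ and then $B\to\infty$ proves (c). Clearly (c) implies (a). ∎

*Proof of Theorem 4.4.* Both lower bounds follow from Corollary 3.2, with $m=n$ in part (b).

For the upper bound in (a), let $\epsilon=\sqrt{(m+1)/n}$. If $\epsilon>1/2$, coin flips suffice. Otherwise, Proposition 4.2 gives

$$R_n\le\delta_m^2+2\epsilon B^2+\frac{\epsilon B^2}{2v}\le\delta_m^2+\frac{\epsilon B^2}{v}.$$

For (b), consider the phase $2^j\le|A_t|<2^{j+1}$, with $j\ge1$. In this phase use the span of the constants and a space of dimension at most $2^{j-1}-1$ that approximates $\mathcal F$ uniformly within $O(2^{-j\alpha})$. Then $\beta_t\le2$, and the phase contributes $O(2^{j(1-2\alpha)})$ to (8). The sum over $2^j\le n$ is $O(n^{1-2\alpha})$. ∎

### B.2 Adjustment and Adaptive Assignment

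*Proof of Theorem 5.1, sufficiency.* Under (b), choose $\epsilon_n\to0$ such that $h_n=\log(2\mathcal N_n(\epsilon_n))=o(n)$. Choose a multiple $n_0$ of $k$ with $h_n\ll n_0\ll n$, and assign the first $n_0$ units by coin flips with probability $p$. The variable

$$T_i=\frac{1-p}{p}D_iY_i+\frac p{1-p}(1-D_i)Y_i$$

satisfies $E[T_i\mid X_i]=f(X_i)$ and $E[T_i^2]\le K/v$.

Let $\hat f$ minimize the pilot average of $g(X_i)^2-2T_ig(X_i)$ over $g$ in a smallest $\epsilon_n$-net. This loss has mean $\|g-f\|^2-\|f\|^2$ and envelope $B^2+2B|T_i|$. Symmetrization and the maximal inequality for finitely many Rademacher sums give, uniformly over $\mathcal M_n(K)$,

$$E\|\hat f-f\|^2\le\epsilon_n^2+O\big(\sqrt{h_n/n_0}\big)\to0.$$

Assign the remaining units by coin flips, and let $\tilde\theta_n$ be their average of $H_i(Y_i-\hat f(X_i))$. By (1),

$$(n-n_0)E(\tilde\theta_n-\theta)^2=V^*+E\|\hat f-f\|^2/v.$$

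Since $V^*$ is bounded on $\mathcal M_n(K)$, this proves (a). Alternatively, assign the remaining units by the walk of Proposition 4.2 with $L=\operatorname{span}\{1,\hat f\}$ and $\epsilon=1/2$. Its expected imbalance is at most $2E\|\hat f-f\|^2+O(1/n)$. ∎

*Proof of Theorem 5.1, necessity.* Suppose (b) fails. Then there are $\epsilon,c>0$ such that, along a subsequence, $\mathcal F_n$ contains an $\epsilon$-separated finite set of size at least $e^{cn}$. Let $f$ be uniform on this set. Independently, let $\theta$ have density $\cos^2(\pi\theta/2)$ on $[-1,1]$, which has Fisher information $\pi^2$. Put

$$\gamma=\min\Big\{c,\frac{\epsilon^4}{8B^4}\Big\},\qquad\sigma^2=\frac{16B^2}{v^2\gamma}.$$

With independent standard normal errors $e_i(1),e_i(0)$, let

$$Y_i(1)=f(X_i)+p\theta+p\sigma e_i(1),\qquad Y_i(0)=f(X_i)-(1-p)\theta+(1-p)\sigma e_i(0).$$

The outcome model is $f$, the treatment effect is $\theta$, and $V^*=\sigma^2$. These populations lie in $\mathcal M_n(K)$ for $K=(B+1)^2+\sigma^2$. Fix any adaptive experiment, and include its seed in the data.

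*Step 1: Information.* Given $f$, the score for $\theta$ is $s=\sigma^{-1}\sum_i(2D_i-1)e_i(D_i)$. It is a martingale sum, so $Es^2=n/\sigma^2$. It also equals a function of the data and $\theta$ minus $(v\sigma^2)^{-1}\sum_i(D_i-p)f(X_i)$. Define

$$J=\frac1nE\operatorname{Var}\Big(\sum_i(D_i-p)f(X_i)\ \Big|\ \text{data},\theta\Big).$$

In the finite mixture over $f$, the score is $E[s\mid\text{data},\theta]$. Its mean Fisher information is therefore $n/\sigma^2-nJ/(v^2\sigma^4)$.

The van Trees inequality (Gill and Levit, 1995) bounds the Bayes risk below by the reciprocal of the mean information plus the prior information. Using $1/(1-x)\ge1+x$ for $x<1$, every estimator satisfies

$$nE(\tilde\theta_n-\theta)^2\ge\sigma^2+J/v^2-\pi^2\sigma^4/n.$$

It remains to bound $J$ away from zero.

*Step 2: Pooling.* Draw $N=2n$ units with the same $(f,\theta)$. Let $\mathcal O$ consist of $\theta$ and the covariates and both potential outcomes of all $N$ units. Run the experiment on each $n$-element subset with an independent seed. Its data and assignments are functions of $\mathcal O$ and that seed.

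Let $\Sigma$ be the matrix of Lemma A.1, computed conditionally on $\mathcal O$. Write $\mathbf f=(f(X_i))_{i=0}^M$, $\bar{\mathbf f}=E[\mathbf f\mid\mathcal O]$ and $\Omega=\operatorname{Cov}(\mathbf f\mid\mathcal O)$. Further conditioning lowers expected variance, so

$$nJ\ge\sum_S\nu(S)E[(w^S)'\Omega w^S]=E\operatorname{tr}(\Sigma\Omega).$$

Fix $\eta\in(0,1)$. If the block $\Sigma_0$ indexed by $1,\dots,M$ has $r_0$ eigenvalues below $\eta$, then

$$\kappa^M\le\det\Sigma_0\le\eta^{r_0}e^{\operatorname{tr}\Sigma_0}\le\eta^{r_0}e^M.$$

Let $\Pi$ project onto the eigenvectors of $\Sigma$ with eigenvalues below $\eta$. By interlacing, its rank is at most $r=1+N\log(e/\kappa)/\log(1/\eta)$. Since $\Sigma\succeq\eta(I-\Pi)$,

$$E|(I-\Pi)(\mathbf f-\bar{\mathbf f})|^2\le nJ/\eta.\tag{9}$$

Put $\zeta=\epsilon/8$. Choose $\eta$, independently of $n$, so small that $(1+4B/\zeta)^{r-1}\le e^{\gamma n/8}$.

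*Step 3: Counting.* Define the $\mathcal O$-measurable set

$$\mathcal A=\big\{\mathbf g\in[-B,B]^N:\ |(I-\Pi)(\mathbf g-\bar{\mathbf f})|\le\zeta\sqrt N\big\}.$$

Suppose $J\le\eta\zeta^2$. By (9) and Markov's inequality, $\Pr(\mathbf f\in\mathcal A)\ge1/2$.

On $\mathcal A$, the vector $\Pi(\mathbf g-\bar{\mathbf f})$ lies in a ball of radius $2B\sqrt N$ in at most $r$ dimensions. So $\mathcal A$ is covered by at most $(1+4B/\zeta)^r$ balls of radius $2\zeta\sqrt N$.

Let $f_1,f_2$ be fresh independent draws from the prior. Given the covariates, any one of these balls contains $\mathbf f_1$ with probability at most $\sqrt\chi$, where

$$\chi=\Pr\big(|\mathbf f_1-\mathbf f_2|^2\le\epsilon^2N/4\ \big|\ X_0,\dots,X_M\big).$$

The draws coincide with probability at most $e^{-cn}$. Otherwise they are $\epsilon$-separated, and Hoeffding's inequality applies. Thus $E\chi\le e^{-cn}+e^{-n\epsilon^4/(8B^4)}\le2e^{-\gamma n}$. For large $n$,

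$$\Pr(\mathbf f_1\in\mathcal A)\le(1+4B/\zeta)^r\sqrt2\,e^{-\gamma n/2}\le e^{-\gamma n/4}.$$

Compare the laws of $(f,\mathcal O)$ and $(f_1,\mathcal O)$ on this event. The data processing inequality shows that the mutual information satisfies

$$I(f;\mathcal O)\ge\gamma n/8-\log2.$$

On the other hand, comparison with the Gaussian model that has $f=0$ gives

$$I(f;\mathcal O)\le\frac{NB^2}{2\sigma^2}\Big(\frac1{p^2}+\frac1{(1-p)^2}\Big)\le\frac{nB^2}{v^2\sigma^2}=\frac{\gamma n}{16}.$$

These bounds conflict for large $n$. Hence $J>\eta\zeta^2$ eventually along the subsequence, for every experiment. By Step 1, (a) fails. ∎

## References

Armstrong, T. B. (2022). Asymptotic efficiency bounds for a class of experimental designs. arXiv:2205.02726.

Bai, Y., J. Liu, A. M. Shaikh and M. Tabord-Meehan (2023). On the efficiency of finely stratified experiments. Working paper.

Bai, Y., J. P. Romano and A. M. Shaikh (2022). Inference in experiments with matched pairs. *Journal of the American Statistical Association* 117.

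Bansal, N. (2019). On a generalization of iterated and randomized rounding. *STOC*. arXiv:1811.01597.

Bansal, N. and S. Garg (2017). Algorithmic discrepancy beyond partial coloring. *STOC*.

Bhatia, R. (1997). *Matrix Analysis*. Springer.

Cytrynbaum, M. (2024). Finely stratified rerandomization designs. arXiv:2407.03279, revised August 2026.

Cytrynbaum, M. (2026). The limits of experimental design: covariate balance beyond low dimension. arXiv:2608.18057.

Deville, J.-C. and Y. Tillé (2004). Efficient balanced sampling: the cube method. *Biometrika* 91.

Gill, R. D. and B. Y. Levit (1995). Applications of the van Trees inequality: a Bayesian Cramér–Rao bound. *Bernoulli* 1.

Hahn, J. (1998). On the role of the propensity score in efficient semiparametric estimation of average treatment effects. *Econometrica* 66.

Harshaw, C., F. Sävje, D. A. Spielman and P. Zhang (2024). Balancing covariates in randomized experiments with the Gram–Schmidt walk design. *Journal of the American Statistical Association* 119.

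Kallus, N. (2018). Optimal a priori balance in the design of controlled experiments. *Journal of the Royal Statistical Society B* 80.

Larsen, K. G. (2019). Constructive discrepancy minimization with hereditary L2 guarantees. *STACS*. arXiv:1711.02860.

Ledoux, M. and M. Talagrand (1991). *Probability in Banach Spaces*. Springer.

Lovász, L., J. Spencer and K. Vesztergombi (1986). Discrepancy of set-systems and matrices. *European Journal of Combinatorics* 7.

Lueker, G. S. (1998). Exponentially small bounds on the expected optimum of the partition and subset sum problems. *Random Structures & Algorithms* 12.

Morgan, K. L. and D. B. Rubin (2012). Rerandomization to improve covariate balance in experiments. *Annals of Statistics* 40.

Robins, J. M. and Y. Ritov (1997). Toward a curse of dimensionality appropriate (CODA) asymptotic theory for semi-parametric models. *Statistics in Medicine* 16.

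Turner, P., R. Meka and P. Rigollet (2020). Balancing Gaussian vectors in high dimension. *COLT*.

Wager, S., W. Du, J. Taylor and R. J. Tibshirani (2016). High-dimensional regression adjustments in randomized experiments. *PNAS* 113.

Wang, Y. and X. Li (2022). Rerandomization with diminishing covariate imbalance and diverging number of covariates. *Annals of Statistics* 50.
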